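\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\nc}{\mathrm{ncRCD}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Poincar\'e inequality on boundaries of RCD spaces]{Poincar\'e inequality on boundaries of noncollapsed RCD spaces and the intrinsic distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a relative isoperimetric inequality and a Neumann--Poincar\'e inequality on the boundary of a noncollapsed $\mathrm{RCD}(K,N)$ space. The constants depend only on $K$, $N$ and a lower volume bound. It follows that every connected component of the boundary is connected by Lipschitz paths, which answers a question of De Philippis and Gigli. We also show that the intrinsic distance of the boundary is locally comparable to the ambient distance, and that it is continuous under noncollapsed Gromov--Hausdorff convergence.
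\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N\ge2$ be an integer and $n=N-1$. An $\mathrm{RCD}(K,N)$ space $X$ with reference measure $\m=\cH^N$ is called noncollapsed, or $\nc(K,N)$. Examples are complete $N$-manifolds with convex boundary and $\mathrm{Ric}\ge K$, their noncollapsed limits, and Alexandrov spaces. The balls of $X$ satisfy a Neumann--Poincar\'e inequality \cite{R}. This paper is about the same inequality on the boundary of $X$.

In 2018, De Philippis--Gigli \cite{DG2} defined the boundary $Y=\p X$ as the closure of the top singular stratum $\mathcal S^{N-1}\setminus\mathcal S^{N-2}$; see \cite{KM} for another definition. They asked whether $Y$ is rectifiable with locally finite measure, and whether \emph{each connected component of $Y$ is connected by Lipschitz paths}. Bru\`e--Naber--Semola \cite{BNS} answered the first question. The second asks whether the intrinsic distance
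\[
d_Y(x,y)=\inf\{\text{length of }\gamma\ :\ \gamma\subset Y\text{ joins }x\text{ to }y\}
\]
is finite on components. This distance is the one used in the gluing problems of \cite{DG2,KKS}; see \cite{Dbl} for recent work on the double.

For Alexandrov spaces, Perelman--Petrunin \cite{PP} showed that $d_Y$ is locally comparable to $d$, and Petrunin \cite{Pet} showed that it is continuous under noncollapsed convergence. Their proofs rest on triangle comparison. Under a Ricci bound, even a smooth convex boundary inherits no curvature bound, and the compactness theorem for boundaries in \cite{Per} assumes bounds on further curvature terms and on the intrinsic diameter. The charts of \cite{BNS} are only bi-H\"older. Where they exist, they can be combined with the work of Semmes \cite{Se} to produce curves. But they miss a set of codimension one in $Y$, which may separate $Y$.

For area-minimizing hypersurfaces in Euclidean space, a uniform Neumann--Poincar\'e inequality is due to Bombieri--Giusti \cite{BG}. Ding \cite{D} extended it to minimal graphs over noncollapsed manifolds with Ricci curvature bounded below. We adapt his method to $Y$. Write $\sigma$ for $\cH^n$ restricted to $Y$, and $\lip f(x)=\limsup_{Y\ni y\to x}|f(y)-f(x)|/d(x,y)$.

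\begin{theorem}\label{main}
For $N\ge2$ and $v>0$ there is $\Theta=\Theta(N,v)\ge1$ with the following property. Suppose that
\begin{equation}\label{hyp}
X\text{ is }\nc(-(N-1),N),\qquad p\in Y,\qquad \m(B_1(p))\ge v,
\end{equation}
and let $0<r\le1/\Theta$. Then $\Theta^{-1}r^n\le\sigma(B_r(p))\le\Theta r^n$. Every open subset $U$ of $Y$, with relative boundary $\p U$, satisfies
\begin{equation}\label{iso}
\min\{\sigma(B_r(p)\cap U),\sigma(B_r(p)\setminus U)\}\le\Theta r\,\cH^{n-1}(\p U\cap B_{\Theta r}(p)).
\end{equation}
Every Lipschitz function $f$ on $Y$, with mean $\bar f=\fint_{B_r(p)}f\,d\sigma$, satisfies
\begin{equation}\label{PI}
\int_{B_r(p)}|f-\bar f|\,d\sigma\le\Theta r\int_{B_{\Theta r}(p)}\lip f\,d\sigma.
\end{equation}
\end{theorem}

Thin slabs show that $\Theta$ must depend on $v$. The proof has four steps.
\begin{enumerate}
\item If $g\ge0$ is harmonic and vanishes on $Y$, then $|\na g|$ is subharmonic across $Y$ wherever $X$ is close to a half-space (\S3).
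\item The same holds at every boundary point. This gives the lower bound for $\sigma$, and the connectedness of the boundaries of blow-up limits and of cross-sections of cones (\S4).
\item A degree argument excludes counterexamples to \eqref{iso} that converge to a half-space or a wedge (\S5).
\item A blow-up argument reduces \eqref{iso} to (2) and (3) (\S5).
\end{enumerate}

Steps (3) and (4) follow the scheme of \cite{D}. There, a set that violates the inequality is localized to a ball which it cuts into comparable parts. It is pushed to Euclidean space by approximations with controlled Jacobian, and singular limits are excluded by the connectedness of cross-sections. Two things are different here. First, $Y$ has no minimizing property, so its lower density and its connectedness need another source, namely (1) and (2). The lower bound for $\sigma$ is a form of the gap estimate conjectured in \cite{BNS} and proved there for limits of smooth manifolds and for Alexandrov spaces. Second, corners have codimension one in $Y$ and cannot be discarded. We cross them using the degree modulo two, as in \cite{Se}, in place of currents.

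Our first application answers the question of De Philippis--Gigli.

\begin{theorem}\label{paths}
Every connected component of the boundary of an $\nc(K,N)$ space is connected by Lipschitz paths. More precisely, there is $\Theta'=\Theta'(N,v)$ such that, under \eqref{hyp},
\[
d(x,y)\le d_Y(x,y)\le\Theta'd(x,y)\qquad\text{for all }x,y\in Y\cap B_{1/\Theta'}(p).
\]
\end{theorem}

The second extends Petrunin's theorem from sectional to Ricci curvature.

\begin{theorem}\label{conv}
Let $X_i\to X$ be $\nc(K,N)$ spaces converging in the pointed Gromov--Hausdorff sense, with boundaries $Y_i$ and $Y$. If $Y_i\ni x_i\to x$ and $Y_i\ni y_i\to y$, then $x,y\in Y$ and $d_{Y_i}(x_i,y_i)\to d_Y(x,y)$ in $[0,\infty]$.
\end{theorem}

The last is a global statement.

\begin{theorem}\label{global}
Let $X$ be $\nc(0,N)$ with Euclidean volume growth and nonempty boundary. Then $Y$ is connected, $d_Y\le\Theta'd$ on $Y$, and the inequalities of Theorem \ref{main} hold for all $p\in Y$ and $r>0$. If $X$ is a smooth manifold with boundary, every positive harmonic function on the Riemannian manifold $Y$ is constant.
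\end{theorem}

\section{Preliminary}

Put $\rho=d(\cdot,Y)$, $\vt(x,r)=\m(B_r(x))/(\omega_Nr^N)$ and $\vt(x)=\lim_{r\to0}\vt(x,r)$. We use Bishop--Gromov comparison, compactness and volume convergence \cite{DG2} freely. All convergence of spaces is pointed and noncollapsed. For $v>0$, let $\mathcal A(v)$ be the class of $\nc(0,N)$ spaces with $\lim_{r\to\infty}\vt(x,r)\ge v$.

A \emph{cone} is an $\nc(0,N)$ metric cone $C(W)$. For $N\ge3$ its cross-section $W$ is $\nc(N-2,N-1)$, and its boundary is the cone over $\p W$. If $K=0$ and $\vt(x,\cdot)$ is constant, then $X$ is a cone with vertex $x$ \cite{DG1,Ke}. The vertices of a cone form its \emph{spine} $\R^k$, which splits off isometrically. If the cone has boundary and $k\ge N-2$, it is a \emph{wedge} $\R^{N-2}\times C([0,\theta])$ with $0<\theta\le\pi$. The case $\theta=\pi$ is the half-space $\R^N_+$.

We recall the following results from \cite[Theorems 1.2, 1.4, 1.8, Remark 1.3, \S3, \S8]{BNS}.
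\begin{itemize}
\item[(B1)] $Y$ is $n$-rectifiable and $\vt\le\frac12$ on $Y$. The points of $\mathcal S^{N-1}\setminus\mathcal S^{N-2}$, called \emph{regular boundary points}, are dense in $Y$ and have full $\sigma$-measure. At such a point the tangent cone is $\R^N_+$ and $\sigma$ has density one. Under \eqref{hyp}, for $r,t\le1$,
\[
\sigma(B_r(p))\le C(N,v)r^n,\qquad \m(B_r(p)\cap\{\rho<tr\})\le C(N,v)\,t\,r^N.
\]
\item[(B2)] If $X_i\to X$, then $\sigma_i\to\sigma$ weakly.
\item[(B3)] Outside a closed set $\Sigma$ of Hausdorff dimension at most $N-2$, $X$ is a topological manifold with boundary $Y\setminus\Sigma$.
\item[(B4)] Given $\ep>0$ there is $\delta>0$ such that the following holds if $X$ is $\nc(-\delta,N)$, $y\in Y$ and $\vt(y,32)>\frac12-\delta$. The ball $B_{16}(y)$ is $\ep$-close to $B_{16}(0)\subset\R^N_+$, and $\sigma(B_r(z))\ge(1-\ep)\omega_nr^n$ for $z\in Y\cap B_1(y)$, $r<1$. There is a map $F:Y\cap B_1(y)\to\R^n$ with $F(y)=0$, whose image contains $B_{1/2}(0)$, such that $\frac14d(x,z)^2\le|F(x)-F(z)|\le C(N)d(x,z)$.
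\item[(B5)] Given $\ep>0$ there is $\delta>0$ such that the following holds if $K=0$, $o\in Y$ and $\vt(o,1/\delta)>\frac12-\delta$. There is a harmonic map $u:B_4(o)\to\R^n$ such that, for all $y\in Y\cap B_1(o)$ and $r\le1$, some linear transform $\tilde u$ of $u$ satisfies
\[
\sup_{B_r(y)}|\na\tilde u|\le C(N),\qquad\fint_{B_r(y)}\big(|\na\tilde u_i\cdot\na\tilde u_j-\delta_{ij}|+r^2|\Hess\tilde u_i|^2\big)\le\ep .
\]
\end{itemize}
Here ``harmonic'' refers to the Laplacian of $X$, so it includes a Neumann condition on $Y$.

Let $K=0$ for the rest of this paragraph and the next two. A harmonic function $u$ is locally Lipschitz \cite{J}. By \cite{G,H1}, $\Hess u\in L^2_{\rm loc}$, $\operatorname{tr}\Hess u=0$, and $\Delta|\na u|^2\ge2|\Hess u|^2$ as measures. For two harmonic functions, $\na u\cdot\na u'$ lies in $H^{1,2}_{\rm loc}$ and obeys the Leibniz rule. Since the Hessian is trace-free,
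\begin{equation}\label{kato}
\Delta|\na u|\ge\frac{|\Hess u|^2}{N|\na u|}.
\end{equation}

A \emph{test function} is a nonnegative compactly supported Lipschitz function with bounded Laplacian. For a compact set $S$ and $h>0$, there is a test function $0\le\xi\le1$, equal to $1$ on $B_h(S)$ and supported in $B_{2h}(S)$, with $h|\na\xi|+h^2|\Delta\xi|\le C(N)$; this is the construction of \cite[Lemma 3.1]{MN}. We call $0\le f\in L^1_{\rm loc}$ \emph{subharmonic} in an open set if $\int f\Delta\chi\ge0$ for all test functions $\chi$ supported there. This property is local, and it implies
\begin{equation}\label{mv}
\operatorname{ess\,sup}_{B_{r/2}}f\le C(N)\fint_{B_r}f .
\end{equation}
To see \eqref{mv}, take $\chi=\xi p_t(x,\cdot)$, where $p_t$ is the heat kernel and $\xi$ is a cutoff between $B_{3r/4}$ and $B_r$. The Gaussian bounds for $p_t$ and $\na p_t$ \cite{JLZ} give $\frac d{dt}\int f\xi p_t\ge-Cr^{-2}\fint_{B_r}f$ for $t\le r^2$ and $x\in B_{r/2}$. Now integrate in $t$.

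A \emph{Dirichlet function} on an open set $O$ is a continuous function $g\ge0$ that is harmonic in $O\setminus Y$ and zero on $O\cap Y$. Approximation by $(g-\ep)_+$ shows that $g\in H^{1,2}_{\rm loc}(O)$ and $\Delta g\ge0$. If $|\na g|$ is subharmonic, then \eqref{mv} and Caccioppoli's inequality give
\begin{equation}\label{lip}
\sup_{B_r}|\na g|\le\frac{C(N)}r\sup_{B_{2r}}g .
\end{equation}
If $g$ is $M$-Lipschitz, cutoff functions give $\Delta g(B_t(y))\le CMt^n$ for $y\in Y$ and small $t$. Hence
\begin{equation}\label{riesz}
0\le\Delta g\le C(N)M\sigma.
\end{equation}

We say that $Y$ is \emph{thick} near $x$ if $\sigma(B_r(y))\ge cr^n$ for some $c>0$, all $y\in Y$ near $x$, and all small $r$. Together with (B1), this gives a uniform capacity density condition \cite[Theorem 5.9]{HK}. So solutions of Dirichlet problems attain continuous data on $Y$ near $x$, and Dirichlet functions satisfy a uniform H\"older estimate up to $Y$ \cite{BMS}. Along a convergent sequence with uniformly thick boundaries, the boundaries converge in the local Hausdorff sense by (B2). Bounded Dirichlet functions then subconverge locally uniformly to a Dirichlet function, and strongly in $H^{1,2}_{\rm loc}$ off the boundary \cite{AH}.

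Finally we need two facts from measure theory. If $\Psi:Y\to\R^n$ is Lipschitz and each component has $\lip\Psi^j\le1$, then
\begin{equation}\label{area}
|\Psi(S)|\le\sigma(S)\qquad\text{for Borel }S\subset Y.
\end{equation}
Indeed, at almost every point the tangent norm of $Y$ embeds isometrically in $\R^N_+$, so it is Euclidean. The area formula \cite{AK} and Hadamard's inequality then give \eqref{area}. Also, for Lipschitz $f$,
\begin{equation}\label{eil}
\int^*\cH^{n-1}(S\cap\{f=t\})\,dt\le C(N)\int_S\lip f\,d\sigma.
\end{equation}
This is Eilenberg's inequality \cite[2.10.25]{F}, applied on countably many pieces on which the Lipschitz constant of $f$ nearly equals $\lip f$.

\section{Harmonic functions on almost Euclidean half-spaces}

In this section $X$ is $\nc(0,N)$.

\begin{proposition}\label{epsreg}
There is $\delta_0=\delta_0(N)\in(0,\frac12)$ such that, if $o\in Y$, $\vt(o)>\frac12-\delta_0$, and $g$ is a Dirichlet function near $o$, then $|\na g|$ is subharmonic near $o$.
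\end{proposition}

On a smooth manifold, the inward derivative of $|\na g|$ is $|\na g|$ times the mean curvature of $Y$. The mean curvature is the inward derivative of $\frac12\log\det(\na u_i\cdot\na u_j)$ for a map $u$ as in (B5). It is nonnegative because Bochner's inequality contains the second fundamental form as a boundary term; compare \cite{H2}. In our setting this determinant may degenerate. We therefore normalize it at each scale and use a Rellich identity, a device familiar from Lipschitz domains \cite{JK}.

Let $\ep>0$ be a small number, to be chosen in terms of $N$. We write $\eta$ for positive quantities that tend to $0$ with $\ep$. The constants $C,c$ depend only on $N$. The constants $C_*$ and $O(1)$ may also depend on $g$, $u$ and the test function.

\begin{lemma}\label{geom}
If $\delta_0$ is small and $g$ does not vanish near $o$, then after rescaling there is a harmonic map $u:B_{\ep^{-3}}(o)\to\R^n$ with the following property. Let $y\in Y\cap B_{1/\ep}(o)$ and $0<r\le1/\ep$. There are an affine transform $\tilde u$ of $u$ and a positive multiple $\tilde g$ of $g$ such that, on the ball $B_{1/\ep}(y)$ of $(X,d/r)$:
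\begin{itemize}
\item $(\tilde u,\rho)$ is an $\ep$-approximation of the half-ball, $|\tilde g-\rho|\le\ep$, and $|\na\tilde u|\le C$;
\item on $\{\rho>\ep\}$ we have $|\na\tilde g|\le C$, the Hessians of $(\tilde u,\tilde g)$ are $\ep$-small in $L^2$, and the Gram matrix of their gradients is $\ep$-close to $I$ in $L^2$.
\end{itemize}
\end{lemma}

\begin{proof}
After rescaling, (B4) and (B5) apply at all the points and scales involved. The assertions on $u$ follow by compactness, since a Lipschitz harmonic function on $\R^N_+$ is an affine function of the first $n$ coordinates.

Let $x_r\in B_r(y)$ satisfy $\rho(x_r)\ge r/2$. Harnack chains give $g\le C(r/\rho)^Cg(x_r)$ on $B_{2r}(y)$. By (B1), a small power of $(r/\rho)^C$ has bounded average there. Local boundedness of subsolutions gives $g\le Cg(x_r)$ on $B_r(y)$. So $g>0$ off $Y$. As $\delta_0\to0$, the rescaled functions $g/g(x_r)$ subconverge to a positive Dirichlet function on $\R^N_+$, which is a multiple of $x_N$. This gives the assertions on $\tilde g$ and its gradient. The Hessian bound follows from Bochner's inequality and a cutoff.
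\end{proof}

Put $G_{ij}=\na u_i\cdot\na u_j$ and $a=|\na g|^2$. For $x\notin Y$, let $B(x)=B_{\rho(x)/2}(x)$. Let $\bar G(x)$ and $\bar a(x)$ be the averages of $G$ and $a$ with weight $(\rho(x)/2-d(x,\cdot))_+$. Define the Whitney regions
\[
W_k(x)=\{z\in B_{k\rho(x)}(x):\rho(z)>\rho(x)/k\}.
\]
By Lemma \ref{geom}, for fixed $k$ the quantities $\bar G$ and $\bar a$ vary by a factor $1\pm\eta$ on $W_k(x)$. Also $G\le C\bar G$ and $a\le C\bar a$. The lemma and iteration over scales give
\begin{equation}\label{slow}
g=(1\pm\eta)\bar a^{1/2}\rho,\qquad C_*^{-1}\rho^\eta\le\bar a\le C_*\rho^{-\eta},\qquad C_*^{-1}\rho^\eta I\le\bar G\le C_*\rho^{-\eta}I.
\end{equation}
Write $(\bar G^{ij})=\bar G^{-1}$, sum over repeated indices, and set
\begin{gather*}
b_u^2=\rho^2\bar G^{ij}\langle\Hess u_i,\Hess u_j\rangle,\qquad b_g^2=\rho^2|\Hess g|^2/\bar a,\qquad \beta(x)^2=\fint_{W_{1000}(x)}(b_u^2+b_g^2),\\
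D=|\bar G^{-1/2}G\bar G^{-1/2}-I|+|a/\bar a-1|,\qquad P=\bar a^{1/2}\bar G^{-1},\qquad d\mu=\bar a^{1/2}\rho^{-2}d\m.
\end{gather*}
Let $\lambda$ be the measure $\Delta|\na g|$ on the complement of $Y$. By \eqref{kato}, $\lambda\ge c\,b_g^2\mu$. Since $\Hess u\in L^2$ up to $Y$, (B1) and \eqref{slow} give, on bounded sets,
\begin{equation}\label{L1}
\int_{\{g<s\}}\frac{\bar a}\rho\,b_u\,d\m\le C_*s^{1/3},\qquad \int g\,b_u^2\,d\mu<\infty .
\end{equation}

Let $\hat G$ be the Gram matrix of the $N$ vectors $(\bar G^{-1/2}\na u,\ \bar a^{-1/2}\na g)$. Let $\zeta\in[0,1]$ be a smooth function of $\hat G$, equal to $1$ if $|\hat G-I|\le\frac18$ and to $0$ if $|\hat G-I|\ge\frac14$. Where $\zeta>0$, let $\nu$ be the unit vector orthogonal to all $\na u_i$ with $\nu\cdot\na g>0$. Define
\[
\tau^2=1-\zeta\,\frac{\nu\cdot\na g}{|\na g|},\qquad E=\rho|\na\zeta|+1_{\{\zeta<1\}}b_u,\qquad \mathbf R=\zeta\big(2(\nu\cdot\na g)\na g-a\nu\big),
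\]
with $\tau=1$ and $\mathbf R=0$ where $\zeta=0$. The field $\mathbf R$ is a combination of the $\na u_i$ and $\na g$, with coefficients in $H^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$ off $Y$.

\begin{lemma}\label{local}
Normalize $u$ and $g$ so that $\bar G(x)=I$ and $\bar a(x)=1$. Then
\begin{gather}
|\bar G-I|+|\bar a-1|+\rho|\na\bar G|+\rho|\na\bar a|\le C\beta(x)\quad\text{on }W_{100}(x),\label{osc}\\
\fint_{B(x)}D^2\le C\beta(x)^2,\qquad\fint_{B(x)}E\le\eta\beta(x)^2,\qquad\beta(x)+\fint_{B(x)}\tau\le\eta.\label{avg}
\end{gather}
Moreover, $\mathbf R\cdot\na g=a^{3/2}(1-\tau^2)$, $\big|\mathbf R-|\na g|\na g\big|\le C\bar a\tau$, and
\begin{equation}\label{div}
\Big|\dv\mathbf R-\tfrac12P^{ij}\na g\cdot\na G_{ij}\Big|\le C\frac{\bar a}\rho\Big(\big(\tau1_{\{\zeta=1\}}+D\big)b_u+E\Big).
\end{equation}
\end{lemma}

\begin{proof}
The entries of the Gram matrix of $(u,g)$ have gradients at most $C(b_u+b_g)/\rho$ on $W_{1000}(x)$. The Poincar\'e inequality on chains of balls gives \eqref{osc} and the bound on $D$. The smallness of $\beta$ and $\tau$ comes from Lemma \ref{geom}. The mean of the Gram matrix on $B(x)$ is $\eta$-close to $I$. So the Sobolev--Poincar\'e inequality, with some exponent $q>2$, shows that $\{\zeta<1\}$ has density at most $C\beta(x)^q$ in $B(x)$. On that set $E\le C(b_u+b_g+\beta(x))$, and $E=0$ elsewhere. Hence $\fint_{B(x)}E\le C\beta(x)^{1+q/2}$.

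The two algebraic statements on $\mathbf R$ are immediate. On $\{\zeta>0\}$, the vectors $\na u_i,\nu$ form a basis almost everywhere. Differentiating $\nu\cdot\na u_i=0$ and $|\nu|=1$ gives
\[
\na_e\nu=-G^{ij}\Hess u_i(e,\nu)\na u_j,\qquad\dv\nu=-\tfrac12G^{ij}\nu\cdot\na G_{ij},
\]
where $(G^{ij})=G^{-1}$. The divergence equals the trace here because the Hessians are trace-free. The terms with $\Hess g$ cancel in
\[
\dv\big(2(\nu\cdot\na g)\na g-a\nu\big)=2\langle\na_{\na g}\nu,\na g\rangle+\tfrac a2G^{ij}\nu\cdot\na G_{ij}.
\]
Since $\na_e\nu\perp\nu$, the first term is at most $C\bar a\tau b_u/\rho$. In the second, replacing $aG^{ij}\nu$ by $P^{ij}\na g$ costs at most $C\bar a(\tau+D)b_u/\rho$. On $\{\zeta<1\}$ all terms are bounded by $C\bar aE/\rho$.
\end{proof}

We shall pass from averages to integrals by Fubini's theorem, in the following form. Suppose that $F,F'\ge0$ and $\fint_{B(x)}F\le\fint_{W_k(x)}F'$ for all $x$, where $k$ depends only on $N$. Then, for a test function $\chi$ and a weight $w\ge0$,
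\begin{equation}\label{fub}
\int\chi\,w(g)F\,d\mu\le C\int(\chi+C_*\rho)\,w^*(g)F'\,d\mu,\qquad w^*(t)=\sup_{[t/C,Ct]}w.
\end{equation}
The last integral is over the Whitney regions of points near $\operatorname{spt}\chi$. Note that $g\,d\mu$ is comparable to $\bar a\rho^{-1}d\m$.

Let $\phi\in C^{1,1}$ vanish near $0$, and write $\phi$ for $\phi(g)$. Testing $\lambda$ with $\chi\phi$, and $\dv\mathbf R$ with $\chi\phi'$, gives
\begin{align}
\int\chi\phi\,d\lambda&=\int\chi\phi''a^{3/2}+\int\phi|\na g|\Delta\chi+2\int\phi'|\na g|\na g\cdot\na\chi,\label{id1}\\
\int\chi\phi''a^{3/2}&=\int\chi\phi''a^{3/2}\tau^2-\int\chi\phi'\dv\mathbf R-\int\phi'\,\mathbf R\cdot\na\chi.\label{id2}
\end{align}
Integrals without a named measure are taken with respect to $\m$. Fix a smooth nondecreasing $\kappa$ with $\kappa=0$ on $[0,1]$ and $\kappa=1$ on $[2,\infty)$, and put $\kappa_s(t)=\kappa(t/s)$.

\begin{lemma}\label{small}
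We have $\int_{B_2(o)}g\,d\lambda<\infty$. Let $\chi$ be a test function and $\omega=\tau+\beta+\bar a^{-1/2}|\na g\cdot\na\chi|$. Then
\[
e(s):=\frac1s\int_{B_2(o)\cap\{s<g<2s\}}(\bar a+\bar a^{3/2})\,\omega\ \longrightarrow\ 0\qquad\text{as }s\to0.
\]
\end{lemma}

\begin{proof}
Let $\chi_1$ be a test function equal to $1$ on $B_2(o)$ and supported in $B_3(o)$. Take $\phi_h(t)=\int_0^t\kappa_h$ and $J_h=\int\chi_1\kappa_h'(g)a^{3/2}$. By Lemma \ref{geom}, the averages of $h\kappa_h'(g)(a/\bar a)^{3/2}$ over large Whitney regions are bounded below where $h/C<g<Ch$. Since $\int\bar a<\infty$, \eqref{fub} gives
\begin{equation}\label{layer}
\frac1h\int_{\{h/C<g<Ch\}}\chi_1\bar a^{3/2}\le CJ_h+O(1).
\end{equation}
By \eqref{id1}, $\int\chi_1\phi_h\,d\lambda=J_h+O(1)$. By \eqref{id2}, \eqref{div}, \eqref{L1} and \eqref{avg}--\eqref{layer},
\[
J_h\le\eta J_h+\eta\int_{\{g>h/C\}}\chi_1g\,b_g^2\,d\mu+O(1).
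\]
The part of the last integral over $\{g>4h\}$ is at most $C\int\chi_1\phi_h\,d\lambda$. The rest is at most $CJ_h+O(1)$, by \eqref{layer} and $\beta\le\eta$. Hence $J_h\le\eta J_h+O(1)$, so $J_h$ is bounded and $\int\chi_1g\,d\lambda<\infty$. Also $\int\chi_1\kappa_h'(g)a=-\int\kappa_h(g)\na g\cdot\na\chi_1=O(1)$. Arguing as for \eqref{layer}, we obtain
\begin{equation}\label{bdd}
\frac1s\int_{B_2(o)\cap\{s<g<2s\}}(\bar a+\bar a^{3/2})=O(1).
\end{equation}

Fix $\delta>0$. Call $x$ \emph{good} if $\rho(x)<\delta$ and a nearest point $y\in Y$ has $\vt(y,\rho(x)/\delta)>\frac12-\delta$. We claim that $\fint_{B(x)}\omega\to0$ as $\delta\to0$, uniformly over good $x$. Indeed, after rescaling by $\rho(x)$ the spaces converge to $\R^N_+$. The normalized $g$ converges to $x_N$. The normalized $u$ and the rescaled $\chi-\chi(y)$ converge to harmonic functions of subquadratic growth, hence to affine functions of the first $n$ coordinates. Strong $H^{1,2}$ convergence and Bochner's inequality give the claim.

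Suppose that $x$ is not good and $\rho(x)$ is small. By Bishop--Gromov and volume convergence, no ball $B_t(y)$ with $\rho(x)/\delta\le t<1$ is close to a cone that splits off $\R^{N-1}$. By quantitative stratification \cite[Theorem 2.4]{ABS}, such points with $\rho(x)\le r$ have volume at most $C_\delta r^{3/2}$. Since $\omega$ is bounded, \eqref{slow} shows that their contribution to $e(s)$ tends to $0$. With \eqref{bdd}, letting $s\to0$ and then $\delta\to0$ proves the lemma.
\end{proof}

From now on $\chi$ is supported in $B_1(o)$. Choose $s_0>0$ so small that, for levels $g\le Cs_0$, all Whitney regions used below lie in $B_2(o)$. The next lemma is where the convexity of the boundary enters.

\begin{lemma}\label{sign}
Let $\Lambda\ge2$ and $L\ge\Lambda^2$. If $\ep$ is small in terms of $N$ and $L$, then for $s\le s_0$
\begin{align*}
\int\chi\kappa_s'(g)P^{ij}\na g\cdot\na G_{ij}\ge{}&\frac12\int_{\{s/L<g<s\}}\chi b_u^2\,d\mu-C\Lambda\int_{\{s/\Lambda^2<g<2s\}}\chi b_u^2\,d\mu\\
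&-\frac C\Lambda\int_{B_2(o)\cap\{s<g<2s\}}(\chi+C_*\rho)\beta^2\,d\mu-C_*s^{1/4}.
\end{align*}
\end{lemma}

\begin{proof}
For $x\in\operatorname{spt}\chi$ with $g(x)\le2s$, let $P_s(x)$ be the average of $P(z)$ over $\{s<g(z)<2s\}$ with weight $(10\rho(z)-d(x,z))_+$. Let $y\in Y$ be nearest to $x$, and define $r=r(x)$ by $\sup_{B_r(y)}g=s$. By Lemma \ref{geom}, $g/s$ is close to $\rho/r$ near $B_r(y)$. The weight is supported in a set of volume comparable to $r^N$, which lies in $W_{100}(z)$ for each of its points $z$. Let $\beta_s(x)^2$ and $a_s(x)$ be the averages of $\beta^2$ and $\bar a$ over that set. By \eqref{osc},
\[
|\na P_s|\le\frac{C\beta_s}r|P_s|,\qquad\text{and}\qquad|P_s-P|\le C\beta|P|\ \text{ on }\{s<g<2s\}.
\]
Here we compute after a linear change of $u$ that makes $P_s(x)=a_s^{1/2}I$; then $|\na u|\le C$ near $B_r(y)$. Also $\frac12P\le P_s\le2P$ on $\{s/L<g<2s\}$.

Bochner's inequality holds across $Y$ for every linear combination of the $u_i$. So the matrix-valued measure $\Delta G_{ij}-2\langle\Hess u_i,\Hess u_j\rangle\m$ is positive semidefinite. Test it with the Lipschitz matrix $(1-\kappa_s(g))\chi P_s\ge0$. With $H_s=P_s^{ij}\langle\Hess u_i,\Hess u_j\rangle$, this gives
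\[
\int\chi\kappa_s'(g)P_s^{ij}\na g\cdot\na G_{ij}\ge\int(1-\kappa_s(g))\Big(2\chi H_s-\chi\na P_s^{ij}\cdot\na G_{ij}-P_s^{ij}\na\chi\cdot\na G_{ij}\Big).
\]
The last term is at most $C_*s^{-\eta}\int_{\{g<2s\}}|\Hess u|\le C_*s^{1/4}$. For the middle term,
\[
|\na P_s^{ij}\cdot\na G_{ij}|\le\Lambda\Big(\frac gs\Big)^{1/2}H_s+\frac C\Lambda\Big(\frac gs\Big)^{-1/2}\frac{a_s^{1/2}\beta_s^2}{r^2}.
\]
Where $g\le s/\Lambda^2$, the first summand is absorbed by one of the two copies of $H_s$. Elsewhere it gives the second term of the lemma. Iterating Lemma \ref{geom} gives $g/s\ge c(\rho/r)^{1+\eta}$, so $\fint_{B_{Cr}(y)}(g/s)^{-1/2}\le C$ by (B1). Thus, by Fubini's theorem, the second summand gives the third term of the lemma. The remaining copy of $H_s$ gives the first term. Finally, replacing $P_s$ by $P$ on the left costs at most $C\int_{\{s<g<2s\}}\chi\beta b_u\,d\mu$, which is bounded by the second and third terms.
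\end{proof}

\begin{proof}[Proof of Proposition \ref{epsreg}]
Let $\gamma=1/\log L$, with $L$ large, and let $0<\delta_1<\delta<s_0$. Define
\[
w(s)=\min\Big\{\delta_1^{-1/4}\delta^{-3/4}s,\ (s/\delta)^{3/4},\ (s/\delta)^{-\gamma}\Big\},\qquad\phi(t)=\int_0^{s_0}\kappa_s(t)\,w(s)\frac{ds}s .
\]
Then $\phi'(t)=t^{-1}\int_1^2\kappa'(q)\,w(t/q)1_{\{t/q\le s_0\}}\,dq$. So $\phi$ is concave, $\phi'$ is constant near $0$, and
\[
t\phi'(t)\le Cw(t),\qquad cw(t)\le t\phi'(t)\le\phi(t)\ \ (t\le s_0),\qquad-t\phi''(t)\ge\tfrac14\phi'(t)\ \ (t\ge2\delta_1).
\]
Write $o(1)$ for quantities that tend to $0$ when first $\delta_1\to0$ and then $\delta\to0$. We have $\phi\le\frac43+\frac1\gamma$, and $\phi(t)=\frac43+\frac1\gamma+o(1)$ for each $t>0$. By Lemma \ref{small},
\begin{equation}\label{negl}
\int_{B_2(o)}\frac{w(g)}g\,\bar a\,\omega=o(1).
\end{equation}

Add \eqref{id1} and \eqref{id2} for the function $\int_0^t\phi'\kappa_h$, and let $h\to0$. The term containing $\kappa_h'$ is at most $C\phi'(0)e(h)$, which tends to $0$. The integral of $\chi\phi'\dv\mathbf R$ converges absolutely, by \eqref{div}, \eqref{L1}, \eqref{avg} and Lemma \ref{small}. The terms containing $\na\chi$ are bounded by $C_*\phi'\bar a\omega$. Hence
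\begin{equation}\label{master}
\int\chi\phi\,d\lambda+\int\chi(-\phi'')a^{3/2}\tau^2+\int\chi\phi'\dv\mathbf R\le\int\phi|\na g|\Delta\chi+o(1).
\end{equation}

Consider the following integrals over $\{g<s_0/L\}$, all of which are finite:
\[
I_u=\int\chi w\,b_u^2\,d\mu,\qquad I_g=\int\chi w\,b_g^2\,d\mu,\qquad I_\tau=\int\chi w\,\tau^21_{\{\zeta=1,\ g>2\delta_1\}}\,d\mu.
\]
The corresponding integrals over $\{g\ge s_0/L\}$ are $o(1)$, since $w\le C_*\delta^\gamma$ there. The first two terms of \eqref{master} are at least $cI_g+cI_\tau$. By \eqref{fub}, \eqref{avg} and \eqref{negl},
\[
\int\chi w(D^2+\beta^2)\,d\mu\le C(I_u+I_g)+o(1),\qquad\int\chi wE\,d\mu\le\eta(I_u+I_g)+o(1).
\]
By \eqref{L1}, $\int_{\{g<2\delta_1\}}\chi w\,\tau b_u\,d\mu\le C_*\delta^{-3/4}\delta_1^{1/12}=o(1)$. So the error \eqref{div}, multiplied by $\chi\phi'$ and integrated, is at most
\[
C(\Lambda^{-1}+\eta)(I_g+I_\tau)+C\Lambda I_u+o(1).
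\]

Now integrate Lemma \ref{sign} against $w(s)\,ds/s$ over $(0,s_0)$. By the choice of $\gamma$,
\[
\int_t^{Lt}w(s)\frac{ds}s\ge e^{-1}(\log L)\,w(t),\qquad\int_{t/2}^{\Lambda^2t}w(s)\frac{ds}s\le C\Lambda^2w(t).
\]
Therefore
\[
\int\chi\phi'P^{ij}\na g\cdot\na G_{ij}\ge(c\log L-C\Lambda^3)I_u-C\Lambda^{-1}I_g-o(1).
\]
Choose $\Lambda$ large, then $L$ large, then $\ep$ small, all in terms of $N$. Then the left side of \eqref{master} is at least $-o(1)$. Dominated convergence gives $\int|\na g|\Delta\chi\ge0$.
\end{proof}

\section{Tangent cones and connectedness of boundaries}

Let $C(W)$ be a cone with boundary and vertex $o$, and let $\lambda_1$ be the bottom of the Dirichlet spectrum of $W\setminus\p W$. Its \emph{exponent} is the number $\alpha\ge0$ with $\alpha(\alpha+N-2)=\lambda_1$. By separation of variables, $\R\times C(W)$ has the same exponent as $C(W)$. A wedge of angle $\theta$ has exponent $\pi/\theta$.

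For a Dirichlet function $g$ on $B_1(o)$, the bounded function $h(r)=\|g(r,\cdot)\|_{L^2(W)}$ satisfies $h''+\frac{N-1}rh'\ge\lambda_1r^{-2}h$ weakly. So $h(r)/r^\alpha$ is nondecreasing. The mean value inequality then gives
\begin{equation}\label{growth}
\sup_{B_t(o)}g\le C(N)\,t^{\min\{\alpha,2\}}\sup_{B_1(o)}g\qquad(0<t<1).
\end{equation}

The next lemma removes the singular part of the boundary. Its covering is that of Cheeger--Naber \cite{CN}, weighted by the size of $g$.

\begin{lemma}\label{remove}
Let $X$ be $\nc(0,N)$ and let $Y$ be thick near $x$. Suppose that every cone which is a limit of $(X,d/r_i,y_i)$, with $r_i\to0$ and $y_i\in Y$ near $x$, has exponent at least $1$. Then $|\na g|$ is subharmonic near $x$ for every Dirichlet function $g$ near $x$.
\end{lemma}

\begin{proof}
Let $S$ be the set of $y\in Y$ in a small closed ball about $x$ with $\vt(y)\le\frac12-\delta_0$. It is compact, because $\vt$ is lower semicontinuous. By Proposition \ref{epsreg} and \eqref{kato}, $|\na g|$ is subharmonic off $S$ near $x$. Put $Q(y,r)=r^{N-3}\sup_{B_{4r}(y)}g$.

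We claim that there are $t,\delta,r_0>0$ with the following property. Let $r\le r_0$ and $y\in F\subset S\cap B_r(y)$, and suppose that
\begin{equation}\label{pinch}
\vt(z,\delta r)-\vt(z,r/\delta)\le\delta\qquad\text{for all }z\in F.
\end{equation}
Then $F$ is covered by balls $B_{tr}(y_j)$, $y_j\in F$, with $\sum_jQ(y_j,tr)\le\frac12Q(y,r)$.

Fix a small $t$ and suppose that the claim fails with $\delta,r_0\to0$. Rescale by $r$ and normalize $\sup_{B_4}g=1$. In the limit we get a cone with boundary and a Dirichlet function on it. By \eqref{pinch}, the limit of $F$ lies in the spine $\R^k$, so it is covered by $Ct^{-k}$ balls of radius $t/2$ centered on it. The density of the cone is at most $\frac12-\delta_0$, so $k\le N-2$. If $k\le N-3$, then \eqref{growth} bounds the sum of the $Q$'s by $Ct^{-k}t^{N-3}t\le Ct$. If $k=N-2$, the cone is a wedge of exponent at least $1+2\delta_0$, and the sum is at most $Ct^{2\delta_0}$. For small $t=t(N)$ this is a contradiction.

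Let $r_j=t^jr_0$. By Bishop--Gromov, for each point of $S$ the inequality \eqref{pinch} fails at no more than $J$ of the scales $r_j$, with $J$ independent of the point. Divide $S$ into at most $(l+1)^J$ classes according to the failing indices $j<l$. Cover each class scale by scale. At a failing index the sum of the $Q$'s grows by a bounded factor, and at the other indices it halves. We obtain a cover of $S$ by balls $B_h(y_j)$, $h=r_l$, with $\sum_jQ(y_j,h)\le C_*(l+1)^J2^{-l}$. By Caccioppoli's inequality,
\[
h^{-2}\int_{B_{2h}(S)}|\na g|\le C\sum_jQ(y_j,h)\to0\qquad\text{as }l\to\infty.
\]
Let $\xi$ be the cutoff function of $S$ at scale $h$. Testing with $\chi(1-\xi)$ and letting $l\to\infty$ gives $\int|\na g|\Delta\chi\ge0$.
\end{proof}

\begin{theorem}\label{gap}
For every $N\ge2$ the following hold.
\begin{enumerate}
\item[(i)] Every $N$-dimensional cone with boundary has exponent at least $1$.
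\item[(ii)] Under \eqref{hyp}, $\sigma(B_r(p))\ge c(N,v)r^n$ for $0<r\le1$.
\item[(iii)] If $g$ is a Dirichlet function on an open subset of an $\nc(0,N)$ space, then $|\na g|$ is subharmonic.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $N$. Note that (iii) follows from (i), (ii) and Lemma \ref{remove}.

For $N=2$, a cone with boundary is a sector of angle at most $\pi$, so (i) holds. Let $N\ge3$. By (ii) in dimension $N-1$, $\p W$ is thick. So the boundary of $C(W)$ is thick off the vertex. Blow-up limits away from the vertex split off a line, so the conical ones have exponent at least $1$ by (i) in dimension $N-1$. Let $\varphi\ge0$ be a first Dirichlet eigenfunction of $W$. Then $\alpha>0$, and $g=r^\alpha\varphi$ is a Dirichlet function off the vertex. By Lemma \ref{remove}, $|\na g|=r^{\alpha-1}(\alpha^2\varphi^2+|\na\varphi|^2)^{1/2}$ is subharmonic there. Radial test functions give $(\alpha-1)(\alpha+N-3)\ge0$, which proves (i). The induction hypothesis, or a direct check when $N=2$, also gives
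\begin{equation}\label{conegap}
\sigma(B_1(o))\ge c_1(N,v)\quad\text{for every cone in }\mathcal A(v)\text{ with boundary and vertex }o.
\end{equation}

To prove (ii), call $Z\in\mathcal A(v)$ \emph{defective} if $\p Z\ne\emptyset$ and $\sigma(B_R)=o(R^n)$ as $R\to\infty$. A defective space is not a cone, by \eqref{conegap}.

\emph{Step 1. Let $X_i$ be $\nc(-\ep_i,N)$ with $\ep_i\to0$, and let $y_i\in Y_i$. Suppose that $\sigma_i(B_1(y_i))\to0$ and $\liminf_i\vt(y_i,R)\ge v$ for every $R$. Then $\mathcal A(v)$ contains a defective space.}

Move $y_i$ slightly to a regular boundary point, and fix $0<c_2<\min\{c_1,\omega_n\}$. Let $s_i$ be the supremum of those $s\le\frac12$ with $\sigma_i(B_s(y_i))\ge c_2s^n$. Then $s_i>0$ and $s_i\to0$. A limit $(Z,z)$ of $(X_i,d/s_i,y_i)$ lies in $\mathcal A(v)$. By (B2), $\sigma(\bar B_1(z))\ge c_2$ and $\sigma(B_R(z))\le c_2R^n$ for $R>1$. By \eqref{conegap}, no asymptotic cone of $Z$ has boundary. So $Z$ is defective, by (B2) again.

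\emph{Step 2.} If (ii) fails, it fails along radii tending to $0$, and Step 1 gives a defective space. Let $v^*$ be the supremum of the asymptotic volume ratios of defective spaces. Step 1, applied to blow-downs of a maximizing sequence, gives a defective $Z\in\mathcal A(v^*)$, whose asymptotic volume ratio is then $v^*$. Since $Z$ is not a cone, $\vt(x)>v^*$ at every point. If $\p Z$ were not thick near some $x$, Step 1 would give a defective space in $\mathcal A(\vt(x))$, which is impossible. So Lemma \ref{remove} applies everywhere, and \eqref{lip} holds for all Dirichlet functions on $Z$.

\emph{Step 3.} Let $z\in\p Z$, and let rescalings $(Z_i,z_i)$ of $(Z,z)$ converge to an asymptotic cone with vertex $o$. Choose a regular point $q\in B_1(o)$ of the cone and points $q_i\to q$. By volume convergence and (B1), some ball $B_{3t}(q_i)$ of fixed radius misses $\p Z_i$ for large $i$. Let $g_i\in H^{1,2}_0(B_2(z_i)\setminus\p Z_i)$ solve $\Delta g_i=-1_{B_t(q_i)}$. The $g_i$ are nonnegative and uniformly bounded. They are locally uniformly Lipschitz in $B_2(z_i)$, by \eqref{lip} and the interior gradient estimate \cite{J}. By \eqref{riesz}, the part of $\Delta g_i$ on $\p Z_i$ is locally at most $C\sigma_i$, which tends to $0$. So a limit $g\ge0$ solves $\Delta g=-1_{B_t(q)}$ in all of $B_2(o)$. But $g(o)=\lim g_i(z_i)=0$, which contradicts the strong minimum principle.
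\end{proof}

We can now prove the connectedness results that play the role of Frankel's theorem.

\begin{theorem}\label{conn}
{\rm(i)} If $X\in\mathcal A(v)$ with $v>0$, then $Y$ is connected.

{\rm(ii)} If $C(W)$ is a cone of dimension $N\ge3$, then $\p W$ is connected.
\end{theorem}

\begin{proof}
(i) Suppose that $Y=Y_0\sqcup Y_1$ with both parts closed and nonempty, and fix $z\in Y$. Let $0\le g\le1$ solve the Dirichlet problem in $B_{4R}(z)\setminus Y$ with data $d(\cdot,Y_0)/(d(\cdot,Y_0)+d(\cdot,Y_1))$. Near each point of $Y$, either $g$ or $1-g$ is a Dirichlet function. So $|\na g|$ is subharmonic in $B_{4R}(z)$. Let $B_r\subset B_{3R}(z)$ and $M=\sup_{B_r}|\na g|$. Integrate $|\na g|^2$ by parts against a cutoff, and use \eqref{riesz} and (B1). This gives $\fint_{B_{r/4}}|\na g|^2\le C(N,v)M/r$. By \eqref{mv},
\[
\sup_{B_{r/8}}|\na g|^2\le\frac{C(N,v)}r\sup_{B_r}|\na g|.
\]
So the finite number $T=\sup_{B_{3R}(z)}(3R-d(z,\cdot))|\na g|$ satisfies $T^2\le C(N,v)T$. Hence $|\na g|\le C(N,v)/R$ on $B_{2R}(z)$. For large $R$ this contradicts $g=0$ on $Y_0$ and $g=1$ on $Y_1$.

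(ii) If $\p W$ is disconnected, there is a harmonic function $g$ on $W\setminus\p W$ with boundary values $0$ and $1$ on two complementary closed parts of $\p W$. Extend it to the cone with degree zero. Then $|\na g|$ is subharmonic off the vertex and homogeneous of degree $-1$. For a radial test function $\chi$,
\[
\int|\na g|\Delta\chi=(3-N)\int\chi r^{-2}|\na g|\le0.
\]
The left side is a nonnegative functional of $\chi$. So it vanishes on all test functions supported off the vertex. By \eqref{kato}, $\Hess g=0$ off the boundary. Thus $|\na g|$ is locally constant there, and by homogeneity it is zero. So $g$ is constant, a contradiction.
\end{proof}

\section{Isoperimetric and Poincar\'e inequalities on boundaries}

Let $\Psi:Y\to\R^n$ be Lipschitz and let $U\subset Y$ be open and bounded. Suppose that $z$ lies outside $\Psi(\p U)$ and outside the compact null set $\Psi(\Sigma\cap\bar U)$. By (B3), $\Psi^{-1}(z)\cap U$ is a compact subset of a topological $n$-manifold. So the degree $\deg(\Psi,U,z)\in\mathbb Z_2$ is defined. It is locally constant, additive in $U$, and zero unless $z\in\Psi(U)$. The set $\Psi(\Sigma\cap\bar U)$ may disconnect $\R^n$. The next lemma says that the degree does not jump across it, because $Y$ bounds $X$.

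\begin{lemma}\label{deg}
The function $\deg(\Psi,U,\cdot)$ is almost everywhere constant on each component of $\R^n\setminus\Psi(\p U)$.
\end{lemma}

\begin{proof}
Extend $\Psi$ to a Lipschitz map on $X$. Let $\Omega$ be an open ball whose closure misses $\Psi(\p U)$, and let $z_\pm\in\Omega$ be two points where the degree is defined. Choose coordinates with $z_\pm=(0,\pm b)$ and $b>0$, and choose $\ell>b$ with $\{0\}\times[-\ell,\ell]\subset\Omega$. The set $\bar U\cap\Psi^{-1}(\bar\Omega)$ is compact and lies in $U$. So there is a compactly supported Lipschitz function $\xi$ on $X$ that equals $1$ on this set and $0$ on $Y\setminus U$. Put
\[
F=\big(\Psi^1,\dots,\Psi^{n-1},\ \xi\,(\ell-|\Psi^n|)_+\big):X\to\R^n .
\]
Since $F(\Sigma)$ is null, there are points $w=(w',w_n)\notin F(\Sigma)$ arbitrarily close to $(0,\ell-b)$. For such $w$, $F^{-1}(w)$ is a compact subset of the manifold $X\setminus\Sigma$. The fundamental class of its boundary along $F^{-1}(w)$ is the boundary of the fundamental class of $X\setminus\Sigma$. Hence $F|_Y$ has degree $0$ at $w$.

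On the other hand, $F^{-1}(w)\cap Y$ consists of the points of $U$ that $\Psi$ maps to $(w',\pm(\ell-w_n))$. Near them, $F|_Y$ is $\Psi$ followed by a local homeomorphism. So the degrees of $\Psi$ at these two values, which are close to $z_\pm$, have sum $0$.
\end{proof}

\begin{lemma}\label{degone}
Let $\nc(-(N-1),N)$ spaces $(X_i,y_i)$ converge to a wedge $(Z,o)$. Let Lipschitz maps $\Psi_i:Y_i\to\R^n$ converge locally uniformly to a homeomorphism $\Psi:\p Z\to\R^n$. Let $\Omega$ be a bounded connected open set with $\Psi^{-1}(\bar\Omega)\subset B_R(o)$. Then, for large $i$, $\deg(\Psi_i,Y_i\cap B_R(y_i),\cdot)=1$ almost everywhere in $\Omega$.
\end{lemma}

\begin{proof}
By Lemma \ref{deg}, the degree is almost everywhere constant in $\Omega$ for large $i$. Choose $q\in\Psi^{-1}(\Omega)$ in the interior of a face, and $Y_i\ni q_i\to q$. At a small fixed scale, (B4) gives charts $F_i$ of $Y_i$ around $q_i$, with uniform bi-H\"older bounds. Their inverses subconverge uniformly, on a closed disk, to a continuous injection $h$ into $\p Z$ with $h(0)=q$. So $\Psi_i\circ F_i^{-1}$ converges uniformly to the injection $\Psi\circ h$, which has degree $1$ near $\Psi(q)$. For $z$ near $\Psi(q)$ and $i$ large, all preimages of $z$ in $Y_i\cap B_R(y_i)$ lie in the image of this disk. So the degree is $1$.
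\end{proof}

\begin{lemma}\label{wedge}
Let $(X_i,y_i)$ converge to a wedge $(Z,o)$ of angle $\theta$, as in Lemma \ref{degone}. Let $U_i\subset Y_i$ be open, with $\cH^{n-1}(\p U_i\cap B_R(y_i))\to0$ for all $R$, and suppose that $1_{U_i}\sigma_i\to f\sigma$ weakly. Then either $f\ge\sin(\theta/2)$ almost everywhere, or $1-f\ge\sin(\theta/2)$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\Psi:Z\to\R^n$ be the orthogonal projection along the bisector of the wedge. It maps $\p Z$ homeomorphically onto $\R^n$, with Jacobian $\sin(\theta/2)$. By McShane's extension, $\Psi$ is a locally uniform limit of maps $\Psi_i$ on $X_i$ with $1$-Lipschitz components. Fix a large ball $\Omega\subset\R^n$, and choose $R$ as in Lemma \ref{degone}. Put $V_i=U_i\cap B_R(y_i)$ and $V_i'=(Y_i\setminus\bar U_i)\cap B_R(y_i)$.

Let $\Gamma_i=\Psi_i(\p U_i\cap\bar B_R(y_i))$, so that $\cH^{n-1}(\Gamma_i)\to0$. By Lemmas \ref{deg} and \ref{degone}, on each component of $\Omega\setminus\Gamma_i$ exactly one of $V_i,V_i'$ has degree $1$. Let $D_i$ be the union of the components on which $V_i$ does. Its perimeter in $\Omega$ is at most $\cH^{n-1}(\Gamma_i)$. By the Euclidean relative isoperimetric inequality, $\min\{|D_i|,|\Omega\setminus D_i|\}\to0$.

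Suppose that $|\Omega\setminus D_i|\to0$ along a subsequence. Since $D_i\subset\Psi_i(V_i)$ up to a null set, \eqref{area} gives, for every closed cube $Q\subset\Omega$,
\[
|Q|\le\limsup_i\sigma_i(V_i\cap\Psi_i^{-1}(Q))\le\int_{\Psi^{-1}(Q)}f\,d\sigma .
\]
So $f\ge\sin(\theta/2)$ almost everywhere on $\Psi^{-1}(\Omega)$. In the other case the same holds for $1-f$. Now let $\Omega$ exhaust $\R^n$.
\end{proof}

\begin{theorem}\label{isothm}
For every $v>0$ there is $\Lambda\ge1$ such that, if $X$ is $\nc(-\Lambda^{-4},N)$, $y\in Y$, $\vt(y,\Lambda)\ge v$, and $U\subset Y$ is open, then
\begin{equation}\label{isounit}
\min\{\sigma(B_1(y)\cap U),\sigma(B_1(y)\setminus U)\}\le\Lambda\cH^{n-1}(\p U\cap B_\Lambda(y)).
\end{equation}
\end{theorem}

\begin{proof}
The statement is vacuous for $v>\frac12$, by (B1). Let $v^*$ be the infimum of the $v$ for which it holds, and suppose that $v^*>0$. Then there are counterexamples $(X_i,y_i,U_i)$ with $\Lambda=i$ and $v=v^*-1/i$. Since $\cH^{n-1}(\p U_i\cap B_i(y_i))$ is finite, $\sigma_i(\p U_i\cap B_i(y_i))=0$. Replacing $U_i$ by $Y_i\setminus\bar U_i$ if necessary, we may assume that $U_i$ has at most half of the measure of $B_1(y_i)$.

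\emph{Step 1: localization.} By (B1) and Theorem \ref{gap}, there are $c_0,C_0>0$, independent of $i$, with $c_0r^n\le\sigma_i(B_r(x))\le C_0r^n$ for $x\in Y_i\cap B_1(y_i)$ and $r\le i$. Put $c=2^{-n-1}c_0$. For $x\in U_i\cap B_1(y_i)$, let $r_x$ be the smallest of the radii $r=2,1,\frac12,\dots$ with $\sigma_i(B_r(x)\setminus U_i)\ge cr^n$. It exists because $r=2$ qualifies and $U_i$ is open. Using minimality at $r_x/2$, we get
\begin{equation}\label{bal}
\sigma_i(B_{r_x}(x)\setminus U_i)\ge cr_x^n,\qquad\sigma_i(B_{r_x}(x)\cap U_i)\ge cr_x^n .
\end{equation}
Put $R_i=i^{1/(2n)}$. By Vitali's lemma there are disjoint balls $B_{R_ir_j}(x_j)$, with $r_j=r_{x_j}$, whose fivefold enlargements cover $U_i\cap B_1(y_i)$. Then
\[
\sum_j\cH^{n-1}(\p U_i\cap B_{R_ir_j}(x_j))<\frac1i\,\sigma_i(U_i\cap B_1(y_i))\le\frac{C}{\sqrt i}\sum_jr_j^{n-1}.
\]
So for some $j$ the term on the left is at most $Ci^{-1/2}r_j^{n-1}$. Rescale this ball by $r_j$, and rename its center $y_i$. Now $\cH^{n-1}(\p U_i\cap B_R(y_i))\to0$ for every $R$. Along a subsequence, $X_i\to Z\in\mathcal A(v^*)$ and $1_{U_i}\sigma_i\to f\sigma$ with $0\le f\le1$. By \eqref{bal}, $f$ is neither identically $0$ nor identically $1$.

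\emph{Step 2: points of larger density.} Let $z\in\p Z$ with $\vt(z)>v^*$. Choose $v\in(v^*,\vt(z))$ and the corresponding $\Lambda$. For small $r$, the inequality \eqref{isounit} applies to $(X_i,d/r)$ at boundary points converging to $z$, once $i$ is large. Its right side tends to $0$. So $f\equiv0$ or $f\equiv1$ almost everywhere near $z$.

\emph{Step 3: conclusion.} If $\vt>v^*$ on all of $\p Z$, then $f$ is locally constant with values in $\{0,1\}$. This contradicts Theorem \ref{conn}(i).

Otherwise $Z$ is a cone of density $v^*$. Write $Z=\R^k\times C(W)$, where $\R^k$ is the spine. Off the spine $\vt>v^*$, so $f$ is locally constant there with values in $\{0,1\}$.

If $k\le N-3$, the spine is $\sigma$-null, and its complement $\R^k\times(0,\infty)\times\p W$ in $\p Z$ is connected by Theorem \ref{conn}(ii). If $k=N-2$, then $Z$ is a wedge, and $f$ must be $0$ on one face and $1$ on the other. This contradicts Lemma \ref{wedge}. If $k=N-1$, then $Z=\R^N_+$, and Lemma \ref{wedge} with $\theta=\pi$ gives $f\equiv1$ or $f\equiv0$. Each case is impossible, so $v^*=0$.
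\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bounds on $\sigma$ are (B1) and Theorem \ref{gap}(ii). Under \eqref{hyp}, $\vt(p,\cdot)$ is bounded below on $(0,1]$ in terms of $N$ and $v$. So Theorem \ref{isothm} applies to $(X,d/r)$ for small $r$ and gives \eqref{iso}.

Let $t_0$ be a median of $f$ on $B_r(p)$, and let $U_t=\{f>t\}$. Then $\p U_t\subset\{f=t\}$. By \eqref{iso} and \eqref{eil},
\[
\int_{B_r(p)}|f-t_0|\,d\sigma=\int_\R\min\{\sigma(B_r(p)\cap U_t),\sigma(B_r(p)\setminus U_t)\}\,dt\le C\Theta r\int_{B_{\Theta r}(p)}\lip f\,d\sigma.
\]
Replacing $t_0$ by $\bar f$ costs a factor $2$. Enlarging $\Theta$ gives \eqref{PI}.
\end{proof}

\section{Lipschitz paths and the intrinsic distance}

The passage from a Poincar\'e inequality to curves is an argument of Semmes; see \cite[\S17]{Ch}.

\begin{proof}[Proof of Theorem \ref{paths}]
By scaling we may assume \eqref{hyp}. Theorem \ref{main} holds with a uniform constant at all points of $Y\cap B_1(p)$. Let $f$ be Lipschitz on $Y$ with $\lip f\le1$. By \eqref{PI} and the bounds on $\sigma$, its averages over $B_r(x)$ and over any boundary ball of radius $r/4$ inside $B_r(x)$ differ by at most $Cr$. Summing over scales gives
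\begin{equation}\label{qc}
|f(x)-f(y)|\le\Theta'd(x,y)\qquad\text{for }x,y\in Y\cap B_{1/\Theta'}(p).
\end{equation}

For $\ep>0$, let $d_\ep(x,y)$ be the infimum of $\sum_jd(z_j,z_{j+1})$ over finite chains in $Y$ from $x$ to $y$ with steps at most $\ep$. Since $Y$ is proper, $d_\ep$ increases to $d_Y$ as $\ep\to0$, by Arzel\`a--Ascoli. For each $\ell>0$, the function $f=\min\{\ell,d_\ep(x,\cdot)\}$ is Lipschitz with $\lip f\le1$. So \eqref{qc} gives $d_Y(x,y)\le\Theta'd(x,y)$.

Thus the classes of points at finite intrinsic distance are open in $Y$. They are therefore also closed, and they are the connected components of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
By Theorem \ref{gap}(ii) and (B2), the boundaries converge in the local Hausdorff sense. So $x,y\in Y$, and $d_Y(x,y)\le\liminf d_{Y_i}(x_i,y_i)$ by lower semicontinuity of length.

For the converse, call a function on the boundary of a space \emph{admissible} if it is a locally uniform limit of Lipschitz functions $f_i$ with $\lip f_i\le1$, defined on the boundaries of a sequence of $\nc(K',N)$ spaces converging to that space, for some $K'$. Admissible functions are locally Lipschitz by \eqref{qc}. Their blow-ups are admissible by a diagonal argument. We claim that an admissible function is $1$-Lipschitz for the intrinsic distance.

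First let the space be $\R^N_+$. Blowing up at a point of differentiability and rotating, it suffices to show $b\le1$ when $f=bx_1$ with $b>0$. Let $\Psi_i^j$ be $1$-Lipschitz functions converging to $x_j$ for $2\le j\le n$, and let $\Psi_i=(f_i,\Psi_i^2,\dots,\Psi_i^n)$. By Lemma \ref{degone}, \eqref{area} and (B2), $b\,\omega_nR^n\le\lim\sigma_i(B_1)=\omega_n$ for every $R<1$. So $b\le1$. It follows by blow-up that, in any space, an admissible function has $\lip f\le1$ at all regular boundary points.

Now let $\gamma$ be a unit speed curve in the boundary of a general space. For almost every $t$, $f\circ\gamma$ is differentiable at $t$, and $\gamma$ blows up at $t$ to a line in the boundary of a tangent cone. By the splitting theorem this cone is $\R\times Z'$, and the line is $\R\times\{z_0\}$. The blow-up $f_\infty$ of $f$ is admissible and has slope $(f\circ\gamma)'(t)$ on this line. If $z$ is a regular boundary point of $Z'$, then $\R\times\{z\}$ consists of regular boundary points, so $f_\infty$ is $1$-Lipschitz on it. Such $z$ are dense in $\p Z'$. Hence $|(f\circ\gamma)'(t)|\le1$, which proves the claim.

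Suppose that $d_Y(x,y)<\ell<d_{Y_i}(x_i,y_i)$ along a subsequence. Choose $\ep_i$ with $d_{\ep_i}(x_i,y_i)>\ell$, and put $f_i=\min\{\ell,d_{\ep_i}(x_i,\cdot)\}$. By \eqref{qc}, the $f_i$ subconverge to an admissible function $f$ with $f(y)-f(x)=\ell$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
The boundary is connected by Theorem \ref{conn}(i). Every rescaling of $X$ satisfies \eqref{hyp} at every boundary point, with the same $v$. So Theorems \ref{main} and \ref{paths} hold at all scales. In the smooth case, $(Y,d_Y)$ is therefore a complete manifold with the volume doubling property and a scale-invariant Poincar\'e inequality. By \cite{SC} it satisfies a scale-invariant Harnack inequality, so positive harmonic functions on it are constant.
\end{proof}

\end{document}
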